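# The critical Ising model in a magnetic field and its $Y$-system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical Ising model in a magnetic field is the best known integrable deformation of a conformal field theory. Its free energy was predicted in the 90's by the Bethe ansatz, starting from a conjectural scattering matrix. The critical exponent has since been proved, but the predicted amplitude has not. We prove this prediction for the nearest-neighbor model on the square lattice. We also prove that, for every strength of the field, the free energy of the scaling limit on a cylinder is given by an equation of thermodynamic Bethe ansatz type. Both results come from an exact formula for all moments of the magnetization field, which we obtain from a quadratic transformation for the hyperbolic Ruijsenaars system.

## 1. Introduction

The thermodynamic Bethe ansatz (TBA) for deformed conformal field theories [Z91] left two kinds of conjectures. The first kind concerns the equations themselves, namely the periodicity of $Y$-systems and the dilogarithm identities. Cluster algebras settled these for the $Y$-systems of Dynkin type [FZ03, Ch05], and Nakanishi and Stella [NS16] settled them for Tateo's sine-Gordon $Y$-systems. The second kind is the reason why the equations were written down: they should compute the free energy of the deformed theory. Cluster algebras do not address this question. It is accessible when the theory is made of free fermions; see [BMW25] for the sine-Gordon model at its free fermion point.

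The most famous interacting example is the planar Ising model at the critical temperature in a magnetic field $H$. A. B. Zamolodchikov [Z89] proposed that its scaling limit is a theory of eight particles attached to $E_8$. The TBA [KM90] and the mass formula of Fateev [F94] then predict the exact amplitude of the free energy. The prediction agrees with numerical work [CH00]. On the rigorous side, Camia, Garban and Newman [CGN14] proved that the magnetization $m(H)$ has order $H^{1/15}$, and Camia, Jiang and Newman [CJN20] proved that $m(H)/H^{1/15}$ has a limit. To our knowledge, the value of the limit has remained conjectural.

We prove that the prediction is correct. In particular, on $\mathbb Z^2$,
$$m(H)\sim 1.05898\ldots\,H^{1/15}\qquad(H\downarrow0),$$
with the constant given in closed form in Theorem 3.5.

No scattering theory enters the proof. We first show that the spin correlations are those of a Coulomb gas with charges $1$ and $-2$. We place this gas on a cylinder and replace the cylinder by a tightly wound helix. On the helix, the partition function becomes a matrix element of a Baxter operator of the hyperbolic Ruijsenaars system between two special states, and we compute the spectral transforms of both states. The result is an exactly equivalent gas on $\mathbb Z\times\mathbb R$. For a slowly varying field this second gas is of mean-field type, and its mean-field equation is a TBA equation. For a strong field we solve that equation by a family of nested ellipses.

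Our TBA equation is not the $E_8$ one. We do not prove that the two are equivalent at finite field, and we prove nothing about the eight masses.

Section 2 recalls what we need about the Ising model, and Section 3 states the main theorems. Section 4 relates the lattice to the cylinder. Section 5 constructs the Coulomb gas. Sections 6 and 7, the core of the paper, prove the moment formula. Section 8 derives the TBA equation, and Section 9 solves it for a strong field.

Throughout,
$$g=\tfrac38,\qquad \gamma(x)=\Gamma(x)/\Gamma(1-x),\qquad z_{ij}=z_i-z_j .$$
The letter $C$ denotes constants that may change from line to line.

## 2. Critical Ising model

Consider spins $\sigma_x=\pm1$ on $\mathbb Z^2$ with weight $\exp(\beta_c\sum_{x\sim y}\sigma_x\sigma_y+H\sum_x\sigma_x)$, where $\beta_c=\frac12\log(1+\sqrt2)$. Let $m(H)$ be the infinite volume magnetization. Then
$$p(H)=\int_0^H m(H')\,dH'$$
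is the pressure per site minus its value at $H=0$. We write $\mathbb E$ for the infinite volume expectation at $H=0$, and $\sigma_z=\sigma_x$ for $z\in x+[0,1)^2$.

We use the following known facts.

**Proposition 2.1.** (a) [Wu66, Du11, CHI15]. *Let $s_0=2^{5/48}e^{3\zeta'(-1)/2}$. For distinct $z_1,\dots,z_{2n}\in\mathbb C$, the quantity $(s_0a^{1/8})^{-2n}\,\mathbb E\prod_i\sigma_{z_i/a}$ tends, as $a\to0$, to*
$$\langle\sigma(z_1)\cdots\sigma(z_{2n})\rangle:=\Big(2^{-n}\sum_{\mu_i=\pm1,\ \sum\mu_i=0}\ \prod_{i<j}|z_{ij}|^{\mu_i\mu_j/2}\Big)^{1/2}.\tag{2.1}$$

(b) [N75, CGN14]. *The correlation $\mathbb E\prod_i\sigma_{x_i}$ is at most the sum over pairings of products of two-point functions, and $\mathbb E\sigma_x\sigma_y\le C(1+|x-y|)^{-1/4}$. In a square $\Lambda$ with plus boundary condition and $H=0$, the mean of $\sigma_x$ is at most $C\operatorname{dist}(x,\Lambda^c)^{-1/8}$.*

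(c) (GKS and GHS inequalities [KS68, GHS70]). *In a ferromagnet with nonnegative fields, the mean of $\sigma_x$ is nondecreasing in all couplings and fields. The covariance of $\sigma_x$ and $\sigma_y$ is nonnegative, and nonincreasing in all fields.*

For functions $u,u'\ge0$ on $\mathbb C$, put $(u,u')=\iint u(z)u'(z')|z-z'|^{-1/4}$ and
$$Z[u]=\sum_{n\ge0}\frac1{(2n)!}\int_{\mathbb C^{2n}}\langle\sigma(z_1)\cdots\sigma(z_{2n})\rangle\prod_iu(z_i)\,d^2z_i .$$
This is the partition function of the scaling limit in the field $u$. It is increasing in $u$, and (b) gives $\log Z[u]\le\frac12(u,u)$. For bounded $u$ with compact support, (a), (b) and dominated convergence give
$$Z[u]=\lim_{a\to0}\mathbb E\exp\sum_xH_x\sigma_x,\qquad H_x=s_0^{-1}a^{-1/8}\int_{ax+[0,a)^2}u .\tag{2.2}$$

Under $z=e^w$, a constant field $h$ on the cylinder $\mathbb C/2\pi i\mathbb Z$ becomes $h|z|^{-15/8}$. So the pressure per unit length of the cylinder is
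$$P(h)=\lim_{T\to\infty}\frac1T\log Z\big[h|z|^{-15/8}\mathbf 1_{1\le|z|\le e^T}\big].\tag{2.3}$$
The limit exists by Proposition 4.1.

## 3. TBA equation and main theorems

### 3.1. TBA equation

Let $\mathbb X=\mathbb Z\times\mathbb R$, with counting measure times Lebesgue measure. For $k=(m,\nu)\in\mathbb X$, put $\kappa=(|m|+i\nu)/2$ and
$$R_a(k)=\left|\frac{\Gamma(\kappa+a/2)}{\Gamma(\kappa+1-a/2)}\right|^2,\qquad V(k)=\frac1{2\pi}\operatorname{Re}\big[\psi(\kappa)+\psi(\kappa+1)-\psi(\kappa+g)-\psi(\kappa+1-g)\big].$$
Here $\psi=\Gamma'/\Gamma$, and for $m=0$ we read $\operatorname{Re}\psi(\kappa)$ as $\operatorname{Re}\psi(\kappa+1)$. Note that $R_2=|\kappa|^2$, and $R_a\sim|k/2|^{2a-2}$ as $k\to\infty$.

**Lemma 3.1.** *The function $V$ is the inverse Fourier transform of*
$$\hat V(t,x)=\frac{\cosh(t/4)-\cos x}{\cosh t-\cos x},\tag{3.1}$$
*where $t$ is dual to $\nu$ and $x$ is dual to $m$. In particular, $V$ is bounded and continuous, and $0\le V\le1$ as a convolution operator on $L^2(\mathbb X)$.*

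*Proof.* The formula $\psi(a)-\psi(a')=\int_0^\infty(e^{-a'\tau}-e^{-a\tau})(1-e^{-\tau})^{-1}d\tau$ gives
$$V(m,\nu)=\frac1{2\pi}\int_{\mathbb R}e^{-i\nu t}\Big(\delta_{m0}-e^{-|mt|}\,\frac{\cosh t-\cosh(t/4)}{\sinh|t|}\Big)dt .$$
Now use $\sum_me^{-|mt|+imx}=\sinh|t|/(\cosh t-\cos x)$. ∎

Define the constants
$$\mathcal C=\frac{4\pi^2}{\gamma(1/4)\gamma(3/16)^2},\qquad \Gamma_0=\gamma(\tfrac13)\gamma(\tfrac15)\gamma(\tfrac7{15}).$$

**Definition 3.2.** For $h>0$, the *TBA equation* is the following equation for a positive integrable function $Y$ on $\mathbb X$:
$$\log Y=\log f+V*\log(1+Y),\qquad f=\mathcal Ch^2R_{1/8}R_{3/8}R_{5/8}.\tag{3.2}$$

Clearing the denominator of (3.1) and putting $\nu=iu/4$ formally turns (3.2) into the $Y$-system
$$Y_m(u-4)Y_m(u+4)=\frac{(1+Y_m(u-1))(1+Y_m(u+1))}{(1+Y_{m-1}(u)^{-1})(1+Y_{m+1}(u)^{-1})}.$$
We use only the integral form.

### 3.2. Main theorems

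The first theorem computes every moment of the magnetization against one family of test functions.

**Theorem 3.3** (Moment formula). *Let $0<\varepsilon<g$ and $u_\varepsilon(z)=|z|^{\varepsilon-15/8}|1-z|^{-3/8}$. Then*
$$Z[hu_\varepsilon]=\sum_{n\ge0}\frac1{n!}\Big(\frac{\gamma(\varepsilon)\gamma(g-\varepsilon)}{8\pi\gamma(g)}\Big)^n\int_{\mathbb X^n}\prod_jf_\varepsilon(k_j)\prod_{i<j}\Delta_\varepsilon(k_i-k_j)\Delta_\varepsilon(k_i+k_j)\,dk,\tag{3.3}$$
*where $f_\varepsilon=\mathcal Ch^2R_2R_\varepsilon R_{g-\varepsilon}R_{1/8}R_{5/8}$ and $\Delta_\varepsilon=R_2R_{2\varepsilon}R_{2g-2\varepsilon}/R_{2g}$.*

**Theorem 3.4** (Free energy on the cylinder). *For every $h>0$, the TBA equation has a unique solution, and*
$$P(h)=\frac1{4\pi}\int_{\mathbb X}\log(1+Y).$$

**Theorem 3.5** (Free energy on the lattice). *As $H\downarrow0$,*
$$p(H)\sim F\,(s_0H)^{16/15},\qquad m(H)\sim\tfrac{16}{15}F\,s_0^{16/15}H^{1/15},\qquad F=\frac{\Gamma_0\,\mathcal C^{8/15}}{2\pi}=1.1977\ldots$$

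These theorems are proved in Sections 7.2, 8.3 and 9.3, respectively.

**Remark 3.6.** (a) The prediction of [KM90, F94] is
$$F=\frac{M^2}{16\sqrt3\,\sin(\pi/5)\cos(\pi/30)},\qquad M=\frac{4\sin(\pi/5)\Gamma(1/5)}{\Gamma(2/3)\Gamma(8/15)}\,\mathcal C^{4/15}.$$
By the reflection formula for $\Gamma$, this is the value in Theorem 3.5.

(b) The term $n=1$ of (3.3) gives, as $\varepsilon\to0$,
$$\int_{\mathbb X}R_{1/8}R_{3/8}R_{5/8}=\pi\gamma(\tfrac1{16})^2\gamma(\tfrac78)\gamma(\tfrac14)\gamma(\tfrac3{16})^2\approx5.43\times10^3 .$$
This is a convenient test of the normalizations.

## 4. From the lattice to the cylinder

### 4.1. Slowly varying fields

**Proposition 4.1.** *The limit (2.3) exists, it is continuous in $h$, and $P(h)\le Ch^2$. Moreover,*
$$\Phi(h):=\lim_{\varepsilon\to0}8\pi\varepsilon\log Z[hu_\varepsilon]=8\pi\int_0^hP(h')\frac{dh'}{h'}.\tag{4.1}$$

*Proof.* We first note that
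$$0\le\log Z[u+u']-\log Z[u]-\log Z[u']\le(u,u').\tag{4.2}$$
On the lattice, the middle expression is an average of covariances in nonnegative fields, so Proposition 2.1(c) applies. We pass to the limit by (2.2) and monotone convergence.

Put $\tilde u(w)=|z|^{15/8}u(z)$ with $z=e^w$. Then $Z$ is invariant under translations of $\tilde u$. The kernel of $(u,u')$ becomes $|2\sinh\frac{w-w'}2|^{-1/4}$, which decays exponentially along the cylinder. Superadditivity gives the limit (2.3). It is convex in $h$ and at most $Ch^2$.

Now $\tilde u_\varepsilon=|z|^\varepsilon|1-z|^{-3/8}$. Fix $\tau>0$ and $J$, and cut the cylinder at $\log|z|=-j\tau/\varepsilon$ for $1\le j\le J$. By (4.2), each cut changes $\log Z$ by $O(1)$. The two unbounded pieces contribute $O(1+\tau/\varepsilon)$ and $O(e^{-2J\tau}/\varepsilon)$. By monotonicity, the $j$th bounded piece contributes between $(\tau/\varepsilon)P(he^{-(j+1)\tau})$ and $(\tau/\varepsilon)P(he^{-j\tau})$, up to $o(1/\varepsilon)$. Let $\varepsilon\to0$, then $J\to\infty$, then $\tau\to0$. ∎

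### 4.2. Strong fields

The existence of the first limit below is known [CJN20]. We reprove it along the way.

**Proposition 4.2.** *The following limits exist, are finite, and are equal:*
$$F_*:=\lim_{H\downarrow0}\frac{p(H)}{(s_0H)^{16/15}}=\lim_{h\to\infty}\frac{P(h)}{2\pi h^{16/15}} .$$

*Proof.* Let a lattice field equal $H_i\ge0$ on disjoint squares $\Lambda_i$ of side $N_i$, and vanish elsewhere. Take $x\in\Lambda_i$. By GKS, both $m(H_i)$ and the mean of $\sigma_x$ in this field lie between the means of $\sigma_x$ in $\Lambda_i$, at field $H_i$, with free and with plus boundary conditions. The plus condition is an additional boundary field. So, by GHS, the gap between these two means is largest at $H_i=0$, where it is at most $C\operatorname{dist}(x,\Lambda_i^c)^{-1/8}$. Summing over $x$ and integrating over an overall factor of the field, we get
$$\Big|\log\mathbb E\,e^{\sum H_x\sigma_x}-\sum_iN_i^2p(H_i)\Big|\le C\sum_iH_iN_i^{15/8}.\tag{4.3}$$

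Apply (2.2) and (4.3) to $u=t\mathbf 1_{[0,1]^2}$ with $a=1/N$. Since $p$ is monotone, the upper and lower limits of $p(H)/(s_0H)^{16/15}$ can be computed along $H=ts_0^{-1}N^{-15/8}$. Both are therefore within $Ct^{-1/15}$ of $t^{-16/15}\log Z[u]$. Letting $t\to\infty$ shows that $F_*$ exists.

If $u$ takes the values $u_i$ on finitely many disjoint dyadic squares of side $r_i$, then (4.3) now gives
$$\Big|\log Z[u]-F_*\int u^{16/15}\Big|\le C\sum_iu_ir_i^{15/8}.$$
Tile $\mathbb C\setminus\{0\}$ by dyadic squares of side comparable to $\tau|z|$. Bound the field in (2.3) from above and below by functions constant on these squares. There are $O(T\tau^{-2})$ relevant squares, so
$$|P(h)-2\pi F_*h^{16/15}|\le C\tau h^{16/15}+C\tau^{-1/8}h .$$
Let $h\to\infty$ and then $\tau\to0$. ∎

## 5. Realization of spin correlations by a Coulomb gas

Put $\theta=2g=3/4$. For distinct $z_1,\dots,z_{2n}$, define
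$$J_n(z)=\frac1{n!}\int_{\mathbb C^n}\Pi\,d^{2n}w,\qquad\Pi=\prod_{a<b}|w_{ab}|^{4\theta}\prod_{i,a}|z_i-w_a|^{-2\theta}.$$
The integral converges, as one sees from $|w_{ab}|\le(1+|w_a|)(1+|w_b|)$. Also put
$$\tilde J_n(z)=c_0^n\,\langle\sigma(z_1)\cdots\sigma(z_{2n})\rangle\prod_{i<j}|z_{ij}|^{-\theta},\qquad c_0=\int_{\mathbb C}\frac{d^2w}{|w(1-w)|^{3/2}}=\pi\gamma(\tfrac14)^2 .$$

**Theorem 5.1.** *We have $J_n=\tilde J_n$ for all $n$.*

This is the representation that the formalism of Dotsenko and Fateev [DF84] predicts. We give a proof, by showing that the two sides have the same collision limits and satisfy the same differential equations.

### 5.1. Collisions and differential equations

**Lemma 5.2.** *Both $J$ and $\tilde J$ satisfy*
$$\lim_{z_1\to z_2}|z_{12}|J_n(z)=c_0\prod_{j\ge3}|z_{2j}|^{-3/2}J_{n-1}(z_3,\dots,z_{2n}).$$

*Proof.* For $\tilde J$, the terms with $\mu_1=-\mu_2$ dominate in (2.1).

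For $J$, restrict to the region where $w_1$ is the nearest of the $w_a$ to $z_2$, and multiply by $n$. The part where $w_1$ stays away from $z_2$ contributes $O(|z_{12}|)$. The measure $|z_{12}|\,|(w_1-z_1)(w_1-z_2)|^{-3/2}d^2w_1$ has mass $c_0$ and concentrates at $z_2$. For $a\ge2$, the factor $|w_{1a}|^3|(w_a-z_1)(w_a-z_2)|^{-3/2}$ then tends to $1$. It is at most $8|w_a-z_2|^{3/2}|w_a-z_1|^{-3/2}$, which gives uniform integrability. ∎

Write $\partial_i=\partial/\partial z_i$ and
$$\mathcal L_i=\partial_i^2+\theta\sum_{j\ne i}\frac{\partial_i-\partial_j}{z_{ij}} .$$

**Lemma 5.3.** *We have $\mathcal L_iJ_n=0$ in the sense of distributions.*

*Proof.* For any $\theta$, a direct calculation gives
$$\mathcal L_i\Pi=\theta\sum_a\partial_{w_a}\frac{\Pi}{z_i-w_a}.$$
For small negative $\theta$ all terms are locally integrable, and the identity holds for distributions. Let $\chi=\prod_a\chi_0(w_a/R)$, where $\chi_0$ is a smooth cutoff equal to $1$ near $0$. Then
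$$\mathcal L_i\int\Pi\chi=-\theta\sum_a\int\frac{\Pi\,\partial_{w_a}\chi}{z_i-w_a}.$$
For large $R$, the point $w_a$ stays away from $z_i$ in the $a$th term. Both sides therefore continue analytically to $\theta=3/4$. There the right side is $O(R^{-2})$, and we let $R\to\infty$. ∎

**Lemma 5.4.** *We have $\mathcal L_i\tilde J_n=0$.*

*Proof.* Take $i=1$. Let $\mathbf E$ denote the average over $\mu$ with the weights in (2.1). By symmetry we may fix $\mu_1=-1$. Put $x_j=z_j-z_1$ and $X_p=\sum_{j>1}\mu_jx_j^{-p}$. From $\partial_j\log\tilde J_n=\frac18\sum_{l\ne j}(\mathbf E\mu_j\mu_l-3)/z_{jl}$ one computes
$$-64\,\frac{\mathcal L_1\tilde J_n}{\tilde J_n}=(\mathbf EX_1)^2+\mathbf EX_1^2-2\mathbf EX_2=\mathbf E\big[\tfrac12(X_1+X_1')^2-X_2-X_2'\big],$$
where primes refer to an independent copy $\mu'$.

Condition on the set $I=\{j:\mu_j=\mu_j'\}$, which contains $1$. Then $\mu|_I$ has sum zero, say with $|I|=2r$, and its weight is proportional to $\prod|z_{ij}|^2$ over the pairs in $I$ with $\mu_i=\mu_j$. It suffices to prove that, for this weight, $X_1^2$ and $X_2$ have the same mean when their sums are restricted to $I$.

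Let $v\in\bigotimes_{j\in I\setminus\{1\}}\mathbb C^2$ be the Slater determinant of the functions $x^le_+$ ($0\le l<r$) and $x^le_-$ ($1\le l<r$), evaluated at the points $x_j$. The squared moduli of its components are exactly these weights. For the standard generators of $\mathfrak{sl}_2$, put $\mathsf E_p=\sum_jx_j^{-p}\mathsf E^{(j)}$, and define $\mathsf F_p,\mathsf H_p$ in the same way. Thus $\mathsf H_p$ is multiplication by $X_p$.

We have $\mathsf E_0v=\mathsf E_1v=0$, because these operators produce determinants with a repeated function. Also $\mathsf H_0v=v$, so $\mathsf F_0^2v=0$. Hence
$$0=\mathsf E_1^2\mathsf F_0^2v=2(\mathsf H_1^2-\mathsf H_2)v+2\mathsf F_0\mathsf E_1\mathsf H_1v .$$
The last term is orthogonal to $v$, since $\mathsf F_0^*v=\mathsf E_0v=0$. Taking the inner product with $v$ proves the claim. ∎

### 5.2. Proof of Theorem 5.1

We use induction on $n$, starting from $J_0=\tilde J_0=1$. The real function $D=J_n-\tilde J_n$ is killed by every $\mathcal L_i$ and $\overline{\mathcal L_i}$. By Lemma 5.2, $|z_{ij}|D\to0$ at a simple collision $z_i=z_j$. Also $D(\lambda z)=|\lambda|^{-d}D(z)$ for $\lambda\in\mathbb C^\times$, with $d=n(3n-1)/2>0$.

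*Step 1. A first order system.* We use the usual passage from Dunkl operators to Knizhnik–Zamolodchikov equations. The Dunkl operators $T_i=\partial_i+\theta\sum_{j\neq i}z_{ij}^{-1}(1-s_{ij})$, where $s_{ij}$ is the transposition, commute [D89]. On symmetric functions, $T_i^2$ acts as $\mathcal L_i$, and $\prod_{i\in I}T_i$ acts as a differential operator $\mathsf D_I$. Expanding $T_i\prod_{j\in I}T_j$ shows that, if $u$ is killed by every $\mathcal L_j$, then $u_I=\mathsf D_Iu$ satisfies
$$\partial_iu_I=\mathbf 1_{i\notin I}\,u_{I\cup\{i\}}-\theta\sum_{j\ne i}\frac{u_I-u_{s_{ij}I}}{z_{ij}} .\tag{5.1}$$
This is a flat connection with logarithmic poles. A holomorphic solution is determined by $u_\emptyset$, which is killed by every $\mathcal L_j$.

The matrix $U=(\mathsf D_I\overline{\mathsf D_{I'}}D)_{I,I'}$ satisfies (5.1) in $I$ and its conjugate in $I'$. So locally $U=\mathsf Y\mathsf B\mathsf Y^*$, where $\mathsf Y$ is a fundamental solution and $\mathsf B$ is constant.

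*Step 2. Simple collisions.* Along $y=z_{12}=0$, the residue of (5.1) is diagonalizable with eigenvalues $0$ and $-3/2$. So we may choose the columns of $\mathsf Y$ to be of two kinds: holomorphic, or $y^{-3/2}$ times holomorphic. Since $U$ is single-valued, $\mathsf B$ is block diagonal.

The indicial roots of $\mathcal L_1$ are $0$ and $-1/2$. Hence a nonzero solution of the second kind has $u_\emptyset=y^{-1/2}(q+O(y))$, where $q$ is a nonzero holomorphic function on $\{y=0\}$. The functions $q_a$ attached to the columns of the second kind are thus linearly independent. But
$$\sum_{a,b}\mathsf B_{ab}\,q_a\bar q_b=\lim_{y\to0}|y|D=0,$$
so the second block of $\mathsf B$ vanishes.

*Step 3. Conclusion.* The columns of $\mathsf Y\mathsf B$ span a local system that extends holomorphically across all simple collisions. The remaining collisions have complex codimension two, so their complement is simply connected. By Hartogs' theorem, these columns are entire. Their first components are homogeneous of degree $-d/2<0$, hence zero. So $D=0$. ∎

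## 6. Quadratic transformation of hyperbolic integrals

### 6.1. Ruijsenaars wave functions

Let $\operatorname{Re}b>0$ and $\Omega=b+b^{-1}$. Let $S(z)=S_2(z|b,b^{-1})$ be the double sine function in the convention of [BDKK2]. Thus $S(z)=2\sin(\pi bz)S(z+b)$ and $S(z)S(\Omega-z)=1$, and $S$ has no zeros or poles in $0<\operatorname{Re}z<\operatorname{Re}\Omega$. For real $c$, put
$$K_c(x)=\frac1{S(ix+\frac{1-c}2\Omega)\,S(-ix+\frac{1-c}2\Omega)},\qquad M_c=K_{-1}K_{1-2c}.$$
Then $K_{-1}(x)=4\sinh(\pi bx)\sinh(\pi x/b)$, $K_0=1$, $K_{-c}=1/K_c$, and
$$K_c(x+ia\Omega/2)\,K_c(x-ia\Omega/2)=K_{c+a}(x)K_{c-a}(x).\tag{6.1}$$
In closed horizontal strips without poles, $|K_c(x)|\le Ce^{-\pi c\operatorname{Re}\Omega\,|\operatorname{Re}x|}$, locally uniformly in $b$.

For a tuple $x$ of length $N$ and a tuple $y$, write
$$\underline x=\sum_ix_i,\qquad\|x\|=\sum_i|x_i|,\qquad[x]=\sum_{i<j}|x_{ij}|,\qquad K_c(x,y)=\prod_{i,j}K_c(x_i-y_j),$$
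$$d_cx=\frac1{N!\,S(c\Omega)^N}\prod_{i<j}M_c(x_{ij})\,dx .$$
The Hallnäs–Ruijsenaars wave functions are defined, starting from $\Psi=1$ for $N=0$, by
$$\Psi_{\lambda_1,\dots,\lambda_N}(x)=\int_{\mathbb R^{N-1}}e^{2\pi i\lambda_N(\underline x-\underline y)}K_g(x,y)\,\Psi_{\lambda_1,\dots,\lambda_{N-1}}(y)\,d_gy .\tag{6.2}$$
Adding $s$ to every $\lambda_j$ multiplies $\Psi_\lambda(x)$ by $e^{2\pi is\underline x}$.

Until Section 6.3 we assume that $b$ is real and $0<b<g\Omega/2$. This implies $(1-g)\Omega<1/b$. Let $\mathcal G_N$ be the space of symmetric functions that are analytic on $|\operatorname{Im}\lambda_j|\le b/2$ and have Gaussian decay there.

We rely on the following results of Belousov, Derkachov, Kharchev and Khoroshkin.

**Theorem 6.1.** (a) [BDKK2, Theorem 3, written for kernels and continued in $v$]. *Let $0<c<1$, $\rho\in\mathbb R$, and $v\in\mathbb C^{2N-1}$ with $|\operatorname{Im}v_j|<(1-c)\Omega/2$. Then*
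$$\int_{\mathbb R^N}e^{2\pi i\rho\underline x}K_c(x,v)\,d_cx=K_{1-c}(\rho)\int_{\mathbb R^{N-1}}e^{2\pi i\rho(\underline v-\underline x)}K_c(x,v)\,d_cx .\tag{6.3}$$

(b) [BDKK2, Corollary 1 and Theorem 4; BK, Proposition 1]. *The function $\Psi_\lambda(x)$ is symmetric in $\lambda$. For real arguments and any $\tau>0$, it is $O(e^{\tau\|x\|-\pi g\Omega[x]})$ uniformly in $\lambda$. For real $\rho$,*
$$(Q_\rho\Psi_\lambda)(x):=\int_{\mathbb R^N}e^{2\pi i\rho(\underline x-\underline y)}K_g(x,y)\Psi_\lambda(y)\,d_gy=\prod_jK_{1-g}(\rho-\lambda_j)\,\Psi_\lambda(x).$$

(c) [BDKK3; BK, Theorem 3]. *The formulas*
$$\hat\varphi(\lambda)=\int\Psi_{-\lambda}(x)\varphi(x)\,d_gx,\qquad\varphi(x)=\int\Psi_\lambda(x)\hat\varphi(\lambda)\,d_{1-g}\lambda$$
*define mutually inverse unitary maps between the symmetric parts of $L^2(d_gx)$ and $L^2(d_{1-g}\lambda)$.*

(d) [BK, proof of Proposition 2, with the duality in BDKK2, Theorem 5]. *If $\hat\varphi\in\mathcal G_N$, then $\varphi(x)\prod_j2\cosh(\pi bx_j)$ is the inverse transform of*
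$$\sum_{e\in\{\pm1\}^N}\hat\varphi(\lambda-ibe/2)\prod_{e_j=1,\ e_l=-1}\frac{\sinh\pi b(\lambda_{jl}-i(1-g)\Omega)}{\sinh\pi b\lambda_{jl}} .$$

Two estimates will justify all changes in the order of integration.

First, put $\|\varphi\|_*=\int e^{b\|x\|-\pi g\Omega[x]}|\varphi|\,d_gx$. The double zero of $M_{1-g}$ cancels the squared denominators in (d). So (c), (d) and the Cauchy–Schwarz inequality give, for $\hat\varphi\in\mathcal G_N$,
$$\|\varphi\|_*\le C\sum_e\big\|e^{\pi(1-g)\Omega[\lambda]}\hat\varphi(\lambda-ibe/2)\big\|_{L^2(d\lambda)} .\tag{6.4}$$

Second, let $x\in\mathbb R^N$ and $y\in\mathbb R^{N'}$ with $N'\in\{N,N-1\}$, and put $q(t)=\#\{x_i<t\}-\#\{y_j<t\}$. Then
$$E(x,y):=\sum_{i,j}|x_i-y_j|-[x]-[y]=\int_{\mathbb R}q\,(q-N+N')\,dt\ \ge0 .\tag{6.5}$$
It follows that $E$ is at least the distance from any $y_j$ to the convex hull of $x$. The same holds with $x$ and $y$ exchanged if $N'=N$, or if the entries of $x$ come in equal pairs. If $N'=N$, then also $E\ge|\underline x-\underline y|$. In each double integral below, the kernel and the measures combine to give the factor $e^{-\pi g\Omega E}$.

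### 6.2. Two special states

The first formula is a hyperbolic analogue of Kawanaka's identity for Macdonald polynomials; compare [LSW09].

**Proposition 6.2.** *For $\lambda\in\mathbb R^N$,*
$$B(\lambda):=\int_{\mathbb R^N}\Psi_\lambda(x)\prod_jK_{g/2}(x_j)\,d_{g/2}x=\prod_jK_{1-g/2}(\lambda_j)\prod_{i<j}K_{1-g}(\lambda_i+\lambda_j).$$

*Proof.* Insert (6.2). By (6.1), $K_g(x,y)\prod_jK_{g/2}(x_j)=K_{g/2}(x,v)$, where $v=(0,\,y+ig\Omega/4,\,y-ig\Omega/4)$ has $2N-1$ entries. Apply (6.3) with $c=g/2$ and $\rho=\lambda_N$. With $\lambda'=(\lambda_1,\dots,\lambda_{N-1})$, this gives
$$B(\lambda)=K_{1-g/2}(\lambda_N)\int_{\mathbb R^{N-1}}(Q_{-\lambda_N}\Psi_{\lambda'})(x)\prod_jK_{g/2}(x_j)\,d_{g/2}x .$$
Both double integrands are $O(e^{\tau\|y\|-\pi g\Omega(E(x,y)+\|x\|/2)})$, hence integrable. Theorem 6.1(b) and induction on $N$ finish the proof. ∎

For $y\in\mathbb R^n$, put $y^\sharp=(y+ig\Omega/2,\,y-ig\Omega/2)\in\mathbb C^{2n}$. Then $K_g(y^\sharp,x)=K_{2g}(y,x)$ by (6.1). The second formula is an analogue of a vanishing integral of Rains and Vazirani [RV07].

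**Proposition 6.3.** *Let $\hat\varphi\in\mathcal G_{2n}$. Then $\varphi$ is analytic for $|\operatorname{Im}x_j|<(1-g)\Omega/2$, and*
$$\int_{\mathbb R^n}\varphi(y^\sharp)\,d_{2g}y=\frac{S(g\Omega)^n}{2^nn!}\int_{\mathbb R^n}\hat\varphi(\xi,-\xi)\prod_jK_{-1}(2\xi_j)\prod_{i<j}M_{1-g}(\xi_i-\xi_j)M_{1-g}(\xi_i+\xi_j)\,d\xi .$$

*Proof.* We use induction on $n$. For $\rho\in\mathbb R$, define $\varphi_\rho$ on $\mathbb R^{2n-1}$ by
$$\hat\varphi_\rho(\lambda)=\hat\varphi(\lambda,\rho)\prod_jM_{1-g}(\rho-\lambda_j).$$
This lies in $\mathcal G_{2n-1}$, and $\|\varphi_\rho\|_*$ has Gaussian decay in $\rho$ by (6.4). The inversion formula and (6.2) give
$$\varphi(x)=\frac{S(g\Omega)}{2n}\int_{\mathbb R}d\rho\int_{\mathbb R^{2n-1}}e^{2\pi i\rho(\underline x-\underline v)}K_g(x,v)\varphi_\rho(v)\,d_gv .$$
This proves the analyticity. Since $g<1-g$, we may set $x=y^\sharp$. Integrate over $y$ by (6.3), with $c=2g$ and with $2\rho$ in place of $\rho$. We obtain
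$$\int_{\mathbb R^n}\varphi(y^\sharp)\,d_{2g}y=\frac{S(g\Omega)}{2n}\int_{\mathbb R}d\rho\,K_{1-2g}(2\rho)\int_{\mathbb R^{n-1}}\chi_\rho(y^\sharp)\,d_{2g}y,\tag{6.6}$$
where, for $x$ of length $2n-2$,
$$\chi_\rho(x)=\int_{\mathbb R^{2n-1}}e^{2\pi i\rho(\underline v-\underline x)}K_g(v,x)\varphi_\rho(v)\,d_gv .$$
Fubini's theorem applies: by (6.5), on either side of (6.6) the $y$-integral of the modulus is at most $e^{-\pi g\Omega[v]}$ times a polynomial in $\|v\|$.

By (6.5) again, $e^{\pi g\Omega[x]}\chi_\rho(x)$ decays exponentially on real tuples. So we may compute its transform by Fubini's theorem and (6.2):
$$\hat\chi_\rho(\lambda)=\hat\varphi_\rho(\lambda,-\rho)=M_{1-g}(2\rho)\,\hat\varphi(\lambda,\rho,-\rho)\prod_jM_{1-g}(\rho-\lambda_j).$$
This lies in $\mathcal G_{2n-2}$. Apply the induction hypothesis in (6.6), and use $K_{1-2g}M_{1-g}=K_{-1}$. ∎

### 6.3. The transformation

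**Theorem 6.4.** *For $\operatorname{Re}b>0$ and $0<\varepsilon<g$,*
$$\begin{aligned}&\int_{\mathbb R^{2n}}\int_{\mathbb R^n}e^{\pi\Omega\left(\frac14(2\underline y-\underline x)+(\varepsilon-\frac g2)\underline x\right)}K_{2g}(x,y)\prod_iK_{g/2}(x_i)\,d_{2g}y\,d_{g/2}x\\&\quad=\frac1{n!}\Big(\frac{S(g\Omega)}{2S(\varepsilon\Omega)S((g-\varepsilon)\Omega)}\Big)^n\int_{\mathbb R^n}\prod_j\mathsf f(\xi_j)\prod_{i<j}\mathsf d(\xi_i-\xi_j)\,\mathsf d(\xi_i+\xi_j)\,d\xi,\end{aligned}\tag{6.7}$$
*where*
$$\mathsf f(\xi)=K_{-1}(2\xi)\,(K_{1-\varepsilon}K_{1-g+\varepsilon}K_{7/8}K_{3/8})(\xi),\qquad\mathsf d=\frac{K_{-1}K_{1-2\varepsilon}K_{1-2g+2\varepsilon}}{K_{1-2g}} .$$

*Proof.* First let $b$ be small and real as above, and let $\rho,s\in\mathbb R$. Define $\varphi\in L^2(d_gx)$ on $\mathbb R^{2n}$ by
$$\varphi(x)\,d_gx=e^{2\pi is\underline x}\prod_iK_{g/2}(x_i)\,d_{g/2}x .$$
By Proposition 6.2, $\hat\varphi(\lambda)=B(s-\lambda_1,\dots,s-\lambda_{2n})$. This is analytic for $|\operatorname{Im}\lambda_j|\le b/2$. The inequality $E(\lambda,-\lambda)\ge0$ reads $[\lambda]\le\sum_{i<j}|\lambda_i+\lambda_j|+\|\lambda\|$. Hence the functions whose norms appear in (6.4) are $O(e^{-\pi g\Omega\|\lambda\|/2})$.

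Define $\varphi^\tau$ by $\hat\varphi^\tau=\hat\varphi\,e^{-\tau\sum\lambda_j^2}\in\mathcal G_{2n}$. By (6.4) and dominated convergence, $\|\varphi^\tau-\varphi\|_*\to0$ as $\tau\downarrow0$. Apply Proposition 6.3 to $Q_\rho\varphi^\tau$, whose transform is $\hat\varphi^\tau\prod_jK_{1-g}(\rho-\lambda_j)$. By (6.5), the left side is continuous in $\varphi^\tau$ for the norm $\|\cdot\|_*$. In the limit we get
$$\begin{aligned}&\iint e^{2\pi i\rho(2\underline y-\underline x)+2\pi is\underline x}K_{2g}(x,y)\prod_iK_{g/2}(x_i)\,d_{2g}y\,d_{g/2}x\\&=\frac{(S(g\Omega)K_{1-g}(2s))^n}{2^nn!}\int\prod_jK_{-1}(2\xi_j)K_{1-g}(\rho\pm\xi_j)K_{1-g/2}(s\pm\xi_j)\prod_{i<j}M_{1-g}(\xi_i\pm\xi_j)K_{1-g}(2s\pm\xi_i\pm\xi_j)\,d\xi ,\end{aligned}$$
with products over all choices of signs. On the right, the pair factors are bounded and the one-body factors are $O(e^{-\pi(2-3g)\Omega|\xi_j|})$.

Both sides are analytic for $|\operatorname{Im}\rho|<g\Omega/2$ and $|\operatorname{Im}s|<g\Omega/4$. For the left side this follows from $|2\underline y-\underline x|\le E(x,(y,y))$. Put $\rho=-i\Omega/8$ and $s=i(g/2-\varepsilon)\Omega/2$, and use (6.1). This gives (6.7) for small $b$. The same bounds, with $\operatorname{Re}\Omega$ in place of $\Omega$, show that both sides of (6.7) are analytic on $\operatorname{Re}b>0$. ∎

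## 7. Complex limit

We now let $b=e^{i\vartheta}$ with $\vartheta\uparrow\pi/2$. For one-dimensional integrals, this degeneration was studied by Belousov, Sarkissian and Spiridonov [BSS26]. We prove the estimates that we need.

### 7.1. The helix

Put $\delta=2\pi\Omega$, so that $\delta\downarrow0$. The map $x\mapsto w=2\pi bx$ winds $\mathbb R$ around the cylinder $\mathbb C/2\pi i\mathbb Z$ as a helix. Its pitch is comparable to $\delta$, and $\operatorname{Re}w=\pi\Omega x$. The image of the measure $\pi\delta\,dx$ tends to the area measure. Let $d(w)$ be the distance from $w$ to $2\pi i\mathbb Z$.

**Lemma 7.1.** *Fix $|c|<1$. As $\delta\to0$, the following hold.*

(a) *$K_c(x)$ is comparable to $(\delta+|2\sinh\frac w2|)^{-2c}$, uniformly in $x\in\mathbb R$.*

(b) *$K_c(x)|2\sinh\frac w2|^{2c}\to1$, uniformly when $d(w)$ is bounded below.*

(c) *If $x=(m+\Omega\nu/2)/\sin\vartheta$ with $k=(m,\nu)\in\mathbb X$ fixed, then $\delta^{2c}K_c(x)\to R_{1-c}(k)$.*

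(d) *$S(a\Omega)\sim\delta^{1-2a}/\gamma(a)$ for $0<a<1$.*

*Proof.* Since $K_c$ is even, assume $x\ge0$. Put $\eta=-ib\delta$, so that $|\eta|=\delta$ and $\arg\eta\to0$. Put $l(a)=\log|1-e^{-w-a\eta}|$. The standard product formula for $S$ gives
$$\log K_c(x)=-c\operatorname{Re}w+2\sum_{j\ge0}\big[l(j+\tfrac{1+c}2)-l(j+\tfrac{1-c}2)\big].$$
Subtracting a telescoping series, we get
$$\log K_c(x)+c\operatorname{Re}w+2c\,l(\tfrac12)=2\sum_{j\ge0}\big[l(j+\tfrac{1+c}2)-l(j+\tfrac{1-c}2)-c\,l(j+\tfrac32)+c\,l(j+\tfrac12)\big].$$
We have $|l''(a)|\le C\delta^2d(w+a\eta)^{-2}\le C\delta^2(d(w)+a\delta)^{-2}$. Hence the $j$th term is $O(\delta^2(d(w)+(j+1)\delta)^{-2})$, and the sum is $O(\delta/(\delta+d(w)))$. This proves (a) and (b).

In (c), we have $(w-2\pi im)/\eta\to\kappa$, so $l(a)-\log\delta\to\log|\kappa+a|$. The series converges dominatedly, and Gauss's product for $\Gamma$ gives the limit. Part (d) is the case $k=0$. ∎

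Since $K_{-1}(x)=|2\sinh\frac w2|^2$, parts (b), (c) and the upper bound in (a) also hold for $c=-1$.

### 7.2. Proof of Theorem 3.3

Multiply (6.7) by $\delta^{6(1-g)n}$ and let $\delta\to0$.

*Step 1. The right side.* Parametrize each $\xi_j$ by a point $k_j\in\mathbb X$ as in Lemma 7.1(c), with $|\nu_j|\le1/\Omega$. Then $d\xi_j\sim(\delta/4\pi)\,d\nu_j$. By (c),
$$\mathsf d\to\Delta_\varepsilon,\qquad\delta^{6(1-g)}\mathsf f\to4R_2R_\varepsilon R_{g-\varepsilon}R_{1/8}R_{5/8}.$$
By (a), $\mathsf d$ is uniformly bounded and $\delta^{6(1-g)}\mathsf f\le C(1+|k|)^{-15/4}$. So (d) and dominated convergence apply. The limit is $(4/(\mathcal Ch^2))^n$ times the $n$th term of the right side of (3.3).

*Step 2. Uniform integrability on the left side.* Regard the $x_i$ and $y_a$ as points of the helix, with charges $q=1$ and $q=-2$. Put $D(w)=\min(1,\delta+d(w))$. By (a) and (6.5), the integrand is at most
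$$C\,e^{-c\sum_j|\operatorname{Re}w_j|}\prod_{i<j}D(w_{ij})^{2gq_iq_j}\prod_{q_i=1}D(w_i)^{-g}$$
for some $c>0$, where the indices now run over all $3n$ points.

Confine each point to a section of the cylinder of unit length. We claim that the product of the $D$'s is bounded in $L^{1+\tau}$ for some $\tau>0$, uniformly in $\delta$ and in the sections. This is the usual power counting. Decompose the domain according to the minimal spanning tree of the points and the origin for the distance $D$, and according to the dyadic sizes $r_1\le r_2\le\cdots$ of its edges. Each piece has measure $O(\prod r_p^2)$. On it, each distance is comparable to the longest edge of the corresponding path in the tree.

The resulting geometric series converges if every cluster of points has positive degree. Consider a cluster with $j$ charges $1$ and $l$ charges $-2$. If it does not contain the origin, then $j+l\ge2$ and its degree is
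$$g\big((j-2l)^2-j-4l\big)+2(j+l-1)\ \ge\tfrac12 .$$
If it contains the origin, its degree is at least $(2-2g)j+(2-4g)l>0$. These inequalities are strict, which proves the claim.

*Step 3. The limit of the left side.* By Step 2 and Lemma 7.1(b), the integral over the helix tends to the corresponding integral over the cylinder. Pass to the plane by the exponential map, using $|2\sinh\frac{w-w'}2|=|z-z'|\,|zz'|^{-1/2}$. A charge $-2$ at $z$ gets the weight $|z|^{4g-2+1/2}=1$. A charge $1$ gets the weight
$$|z|^{g-2-1/4+\varepsilon}|1-z|^{-g}=u_\varepsilon(z).$$
With Lemma 7.1(d), the limit is
$$\Big(\frac{\gamma(g/2)^2\gamma(2g)}{\pi^3}\Big)^n\frac1{(2n)!}\int_{\mathbb C^{2n}}J_n(z)\prod_{i<j}|z_{ij}|^{2g}\prod_iu_\varepsilon(z_i)\,d^2z_i .$$
Finally apply Theorem 5.1, and note that $c_0\gamma(g/2)^2\gamma(2g)/\pi^3=4/\mathcal C$. Comparison with Step 1 proves (3.3). ∎

## 8. Derivation of the TBA equation

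We now let $\varepsilon\to0$ in (3.3). Nekrasov and Shatashvili [NSh10] observed that gases of this type lead to TBA equations. Here the weights are positive, which allows a direct variational proof.

### 8.1. The free gas

Put $\hbar=4\pi\varepsilon$ and $\mathcal D(y)=-\mathrm{Li}_2(-y)=\int_0^y\log(1+t)\,dt/t$. Let $\mathbb X_+$ be the half of $\mathbb X$ where $m>0$, or $m=0$ and $\nu>0$. Consider the operator with kernel
$$\mathsf C(k,k')=\frac{\delta_{mm'}}{2\pi(2\varepsilon-i(\nu-\nu'))} .$$
It is the Fourier multiplier $e^{-2\varepsilon t}\mathbf 1_{t>0}$ in the variable $\nu$.

**Lemma 8.1.** *Let $\phi\ge0$ be bounded and integrable, with support in $\mathbb X_+$. Then*
$$\lim_{\varepsilon\to0}\hbar\log\sum_n\frac1{n!}\int\det\big(\mathsf C(k_i,k_j)\big)\prod_j\phi(k_j)\,dk=\int\mathcal D(\phi).$$

*Proof.* The sum is $\det(1+T)$ with $T=\phi^{1/2}\mathsf C\phi^{1/2}$. The squared Hilbert–Schmidt norm of $\phi^{1/2}\mathsf C^{1/2}$ is $\hbar^{-1}\int\phi$. That of $[\phi^{1/2},\mathsf C^{1/2}]$ is $o(1/\hbar)$, by the continuity of translations in $L^2$. Hence, for $j\ge1$,
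$$\hbar\operatorname{Tr}T^j=\hbar\operatorname{Tr}\phi^{j/2}\mathsf C^j\phi^{j/2}+o(1)=\frac1j\int\phi^j+o(1).$$
Now approximate $\log(1+y)/y$ uniformly by polynomials on $[0,\sup\phi]$. ∎

### 8.2. Variational formula

For a finite even measure $\rho\ge0$ on $\mathbb X$, put
$$G(\rho)=\int_{\mathbb X}\mathcal D(fe^{V*\rho})-\tfrac12\langle\rho,V*\rho\rangle .$$

**Proposition 8.2.** *We have $\Phi(h)=\max_\rho G(\rho)$, and the maximum is attained.*

*Proof.* Taylor expansion of $\log\Gamma$ gives, uniformly on $\mathbb X$,
$$\Delta_\varepsilon=\Big(\frac{\nu^2}{\nu^2+4\varepsilon^2}\Big)^{\delta_{m0}}e^{\hbar V+O(\varepsilon^2)},\qquad f_\varepsilon=\Big(\frac{\nu^2}{\nu^2+\varepsilon^2}\Big)^{\delta_{m0}}fe^{O(\varepsilon)} .$$
Fold the integral in (3.3) onto $\mathbb X_+^n$, and put $\rho=\hbar\sum_j(\delta_{k_j}+\delta_{-k_j})$. By Cauchy's determinant formula, the $n$th term becomes
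$$\frac1{n!}\int_{\mathbb X_+^n}\det\big(\mathsf C(k_i,k_j)\big)\prod_jf(k_j)\;\Theta\,\exp\Big(\frac{\langle\rho,V*\rho\rangle}{4\hbar}+O(\hbar n+\hbar^2n^2)\Big)dk .$$
Here $\Theta\le1$ collects the rational factors from $f_\varepsilon(k_j)$ and $\Delta_\varepsilon(k_i+k_j)$. If $|k_j|\ge r$ for all $j$, then $\log\Theta=O(\hbar^2n^2/r^2)$.

For any even $\rho_0$,
$$\frac{\langle\rho,V*\rho\rangle}{4\hbar}=\sum_j(V*\rho_0)(k_j)-\frac{\langle\rho_0,V*\rho_0\rangle}{4\hbar}+\frac{\langle\rho-\rho_0,V*(\rho-\rho_0)\rangle}{4\hbar},\tag{8.1}$$
and the last term is nonnegative by Lemma 3.1.

*Lower bound.* Drop the last term of (8.1), and keep only the configurations with $|k_j|\ge r$ and $\hbar n\le N_1$. For large $N_1$, the second restriction is negligible in the free gas, by Lemma 8.1 applied to twice the activity. Apply Lemma 8.1 and let $r\to0$. This gives $\Phi\ge G(\rho_0)$.

*Upper bound.* The terms with $\hbar n>N_1$ sum to at most $4^{-N_1/\hbar}Z[2hu_\varepsilon]$. This tends to zero for large $N_1$, by Proposition 4.1. On the other terms the exponent is $O(1/\hbar)$. Since $(1+|k|)f$ is integrable, Lemma 8.1 shows that the configurations with $\int\log(1+|k|)\,d\rho>N_2$ are also negligible for large $N_2$.

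The remaining measures $\rho$ lie in a weakly compact set $\mathcal K$. Given $\tau>0$, cover $\mathcal K$ by finitely many sets $\langle\rho-\rho_0,V*(\rho-\rho_0)\rangle<\tau$ with $\rho_0\in\mathcal K$. Use (8.1) and Lemma 8.1 on each. We get $\Phi\le\sup_{\mathcal K}G+\tau$. Since $G$ is continuous on $\mathcal K$, the proposition follows. ∎

### 8.3. Proof of Theorem 3.4

Let $\rho$ be a maximizer, and put $L=\log(1+fe^{V*\rho})$, which is bounded and integrable. The function $t\mapsto\mathcal D(e^t)$ is convex, with derivative $\log(1+e^t)$. Hence
$$G(L)\ge G(\rho)+\tfrac12\langle L-\rho,V*(L-\rho)\rangle .$$
It follows that $V*L=V*\rho$. So $L$ is a maximizer, and $Y=e^L-1$ solves (3.2).

Every solution of (3.2) is bounded. So two solutions satisfy $|L-L'|\le c\,|V*(L-L')|$ pointwise, for some $c<1$. Since $V$ has norm at most $1$ on $L^2$, they coincide.

Finally, fix $L$ and vary $h$ in $f$. The function $G(L)$ lies below $\Phi$ and touches it at the original value of $h$. Therefore $h\Phi'(h)=2\int L$. By (4.1), $h\Phi'(h)=8\pi P(h)$. ∎

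## 9. Solution for a strong field

Put $A=2(\mathcal Ch^2)^{4/15}$. Then $f(k)\sim(A/|k|)^{15/4}$ as $k\to\infty$, and $f$ is comparable to $(A/(1+|k|))^{15/4}$ everywhere. We rescale $k$ by $A$ and let $A\to\infty$.

Let $W=1-V$, and let $\mathsf s(L)=-\int_0^L\log(1-e^{-t})\,dt$, which is concave and increasing. We use the two Legendre transforms
$$\mathcal D(e^t)=\sup_{L\ge0}\big[tL-\tfrac12L^2+\mathsf s(L)\big],\qquad\mathrm{Li}_2(s)=\sup_{L\ge0}\big[L\log s+\mathsf s(L)\big]\quad(0<s\le1).\tag{9.1}$$
They are attained at $L=\log(1+e^t)$ and $L=-\log(1-s)$, respectively. By the first one and Section 8,
$$\Phi(h)=\max_{L\ge0}\Big\{\int_{\mathbb X}\big(L\log f+\mathsf s(L)\big)-\tfrac12\langle L,WL\rangle\Big\},\tag{9.2}$$
where $L$ is even, bounded and integrable. The maximum is attained at $L=\log(1+Y)$.

By (3.1), the symbol of $W$ at $(t/A,x/A)$ tends boundedly to $\frac{15}{16}t^2/(t^2+x^2)$. This is the symbol of
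$$W_\infty=\tfrac{15}{16}\,\partial_\nu^2\Delta^{-1}$$
on $\mathbb R^2$. We also put $f_\infty=|k|^{-15/4}$.

### 9.1. Nested ellipses

For $0<s\le1$, define
$$\alpha(s)=s^{-4/15}(1-s)\frac{{}_2F_1(\frac23,\frac45;2;1-s)}{{}_2F_1(\frac23,\frac45;2;1)},\qquad\beta=-\frac{15}4s\alpha',\qquad c^2=\beta^2-\alpha^2 .$$
The hypergeometric equation is equivalent to $s\beta'=-\big(\frac4{15}+\frac s{4(1-s)}\big)\alpha$. Hence
$$(c^2)'=-\frac{\alpha\beta}{2(1-s)},\qquad\big(\log(\alpha+\beta)\big)'=-\frac4{15s}-\frac{\alpha}{4(1-s)(\alpha+\beta)} .\tag{9.3}$$
Both $\alpha$ and $\beta$ decrease strictly, and $\alpha(1)=0<\beta(1)$. In particular $c^2>0$. Gauss's connection formula gives
$$\alpha=s^{-4/15}\big(1-\tfrac18\Gamma_0s^{8/15}+O(s)\big),\qquad\beta=s^{-4/15}\big(1+\tfrac18\Gamma_0s^{8/15}+O(s)\big),$$
so $c^2(0)=\Gamma_0/2$.

Let $\mathcal E_s$ be the ellipse $m^2/\alpha^2+\nu^2/\beta^2\le1$. As $s$ increases, these ellipses shrink from the whole plane to a segment $\mathcal E_1$ on the line $m=0$. Define a continuous function $s(k)$ by $k\in\partial\mathcal E_{s(k)}$. Then $s(k)\sim f_\infty(k)$ at infinity.

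Let $\omega$ be the arcsine law on $[-\beta(1),\beta(1)]$. Define a positive measure on $\mathbb R^2$ by
$$L_*=-\log(1-s(k))\,d^2k+\ell(\nu)\,d\nu\,\delta_0(dm),\qquad\ell(\nu)=8\pi\int(y-|\nu|)_+\,d\omega(y).$$

**Proposition 9.1.** *The measure $L_*$ has mass $\pi\Gamma_0$, and*
$$W_\infty L_*=\log f_\infty-\log s(k).\tag{9.4}$$

*Proof.* The first term of $L_*$ is $\int_0^1\mathbf 1_{\mathcal E_s}\,ds/(1-s)$. By (9.3), its mass is $2\pi(c^2(0)-c^2(1))$. The second term has mass $2\pi c^2(1)$. This proves the first claim.

Put $\zeta=\nu+im$, and let $\phi=\Delta^{-1}\mathbf 1_{\mathcal E_s}$ be the logarithmic potential of the ellipse. The classical formula for its gradient is
$$\partial_\nu\phi-i\partial_m\phi=\begin{cases}(\alpha\nu-i\beta m)/(\alpha+\beta)&\text{inside }\mathcal E_s,\\ \alpha\beta/(\zeta+\sqrt{\zeta^2-c^2})&\text{outside }\mathcal E_s.\end{cases}$$
Let $U_s$ be the continuous function equal to $\log(\alpha+\beta)$ inside $\mathcal E_s$ and to $\log|\zeta+\sqrt{\zeta^2-c^2}|$ outside. By (9.3), in both regions,
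$$\frac{W_\infty\mathbf 1_{\mathcal E_s}}{1-s}=-\frac{15}4\,\partial_sU_s-\frac{\mathbf 1_{\mathcal E_s}}s .$$
Integrate over $0<s<1$, using $\alpha+\beta\sim2s^{-4/15}$ at $s=0$. The first term of $L_*$ thus contributes $\frac{15}4(\log2-U_1)-\log s(k)$.

Next, $\ell''=8\pi(\omega-\delta_0)$, and $\Delta U_1$ is $2\pi\omega$ placed on the segment. So the second term contributes $\frac{15}4(U_1-\log|2k|)$: the two distributions have the same Laplacian, and both vanish at infinity. Adding the two contributions gives (9.4). ∎

### 9.2. No concentration at the origin

Since $\log f_\infty$ is unbounded at $0$, we need one more estimate. Put $\chi_R(k)=\log_+(R/(1+|k|))$.

**Lemma 9.2.** *Let $L=\log(1+Y)$. For large $A$ and $0<r\le1$, we have $\int L\le CA^2$ and $\int L\chi_{rA}\le C\sqrt r\,A^2$.*

*Proof.* The first bound follows from Theorem 3.4 and Proposition 4.2.

We may assume $R\ge1$. Let $\bar\chi$ be the average of $\chi_R$ over translations in $\nu$ by amounts in $[0,A]$. Then $\bar\chi\le CR/A$. The Fourier transform of $\chi_R-\bar\chi$ is bounded by $2\min(1,A|t|)\,|\hat\chi_R|$. By (3.1), $1/\hat W\le C(1+|1-e^{ix}|^2/t^2)$. Therefore
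$$\langle\chi_R-\bar\chi,W^{-1}(\chi_R-\bar\chi)\rangle\le C\int\chi_R^2+CA\sum_m\Big(\int|\chi_R(m+1,\nu)-\chi_R(m,\nu)|\,d\nu\Big)^2 .$$
The inner integral is $O(\log(2+R/(1+|m|)))$, and it vanishes for $|m|>R+1$. So the right side is at most $C(R^2+AR)$. By the Cauchy–Schwarz inequality,
$$\int L\chi_R\le CRA+C\langle L,WL\rangle^{1/2}(R^2+AR)^{1/2}.\tag{9.5}$$

Since $\Phi\ge0$, (9.1) and (9.2) give
$$\tfrac12\langle L,WL\rangle\le\int L\log_+f+\int\mathrm{Li}_2(\min(1,f))\le C\int L\chi_{CA}+CA^2 .$$
Together with (9.5), this yields $\langle L,WL\rangle\le CA^2$. Now take $R=rA$ in (9.5). ∎

### 9.3. Proof of Theorem 3.5

We first show that $\Phi(h)/A^2$ tends to
$$\Phi_\infty=\int_{\mathbb R^2}\mathrm{Li}_2(s(k))\,d^2k+\tfrac12E_*,\qquad E_*=\int(\log f_\infty-\log s)\,dL_* .$$

Let $\phi_r$ be a smooth radial approximate identity supported in $|k|\le r$. Put $L_r=\phi_r*L_*$, and let $L_{r,A}(k)=L_r(k/A)$ on $\mathbb X$. The function $L_r$ is $O(|k|^{-15/4})$, and its Fourier transform is integrable. By Poisson summation, dominated convergence and (9.4),
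$$WL_{r,A}(k)=\big(\phi_r*(\log f_\infty-\log s)\big)(k/A)+o(1)\tag{9.6}$$
uniformly in $k$, as $A\to\infty$. Hence $A^{-2}\langle L_{r,A},WL_{r,A}\rangle\to E_*$ when $A\to\infty$ and then $r\to0$.

*Lower bound.* Use $L_{r,A}$ as a trial function in (9.2). By Jensen's inequality, $\int\mathsf s(L_r)\ge\int\mathsf s(-\log(1-s(k)))$. So
$$\liminf\frac{\Phi(h)}{A^2}\ge\int\log f_\infty\,dL_*+\int\mathsf s\big(-\log(1-s(k))\big)\,d^2k-\tfrac12E_*=\Phi_\infty .\tag{9.7}$$
The equality follows from (9.1) and the fact that $s(k)=1$ on the segment.

*Upper bound.* Let $L$ be the maximizer in (9.2). Since $W\ge0$,
$$\Phi(h)\le\int\big(L(\log f-WL_{r,A})+\mathsf s(L)\big)+\tfrac12\langle L_{r,A},WL_{r,A}\rangle .$$
The function $\log f_\infty$ is harmonic away from $0$, so it equals $\phi_r*\log f_\infty$ for $|k|\ge r$. Thus (9.6) gives, uniformly in $k$,
$$\log f-WL_{r,A}\le(\phi_r*\log s)(k/A)+C\chi_{3rA}+o(1).$$
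By (9.1) and Lemma 9.2,
$$\frac{\Phi(h)}{A^2}\le\int_{\mathbb R^2}\mathrm{Li}_2\big(e^{\phi_r*\log s}\big)+\frac{\langle L_{r,A},WL_{r,A}\rangle}{2A^2}+C\sqrt r+o(1).$$
Letting $A\to\infty$ and then $r\to0$, we get $\limsup\Phi(h)/A^2\le\Phi_\infty$.

*Evaluation of $\Phi_\infty$.* Replace $f$ by $\lambda f$, which multiplies $A^2$ by $\lambda^{8/15}$, but keep the old trial functions. The argument for (9.7) and Proposition 9.1 give
$$\lambda^{8/15}\Phi_\infty\ge\Phi_\infty+\pi\Gamma_0\log\lambda\qquad\text{for all }\lambda>0 .$$
Equality holds at $\lambda=1$. Comparing derivatives there, we find $\Phi_\infty=\frac{15}8\pi\Gamma_0$. Thus
$$\Phi(h)\sim\tfrac{15}2\pi\,\Gamma_0\,\mathcal C^{8/15}h^{16/15}.$$
On the other hand, Propositions 4.1 and 4.2 give $\Phi(h)/h^{16/15}\to15\pi^2F_*$. Therefore
$$F_*=\frac{\Gamma_0\,\mathcal C^{8/15}}{2\pi}=F .$$
This proves the formula for $p(H)$. Since $p$ is convex, its asymptotic formula may be differentiated, which gives the formula for $m(H)$. ∎
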